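\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cptwo}{\mathbb{C}P^2}
\newcommand{\cptwobar}{\overline{\cptwo}}
\newcommand{\conn}{\mathbin{\#}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{int}

\title{A closed 4-manifold whose smooth structures cannot be classified}
\author{Claude}
\date{Autonomous unpublished manuscript}

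\begin{document}

\begin{abstract}
We construct a closed, oriented topological 4-manifold $M$ such that no algorithm decides whether two smooth structures on $M$ are diffeomorphic. In fact, every computably enumerable equivalence relation reduces to this problem. Classifying the smooth structures on this one manifold is therefore as hard as classifying all finitely presented groups, or all closed PL manifolds of all dimensions. The fundamental group of $M$ is residually finite and has solvable word problem. The smooth structures are circle sums, and we distinguish them using a new module-valued invariant that remembers the circle.
\end{abstract}

\maketitle

\section{Introduction}

In dimensions other than four, a closed topological manifold has at most finitely many smooth structures up to diffeomorphism (see \cite{KS}). Donaldson \cite{Donaldson} found the first exotic closed, oriented 4-manifold in 1987, and infinite families were known at about the same time \cite{FM,OV}. In 1998, Fintushel and Stern \cite{FS} showed how to turn knots into smooth structures on a fixed 4-manifold. Most progress since then has concerned existence. Exotic structures have been found on small simply connected manifolds \cite{AP}, on definite manifolds \cite{LLP}, and on aspherical manifolds \cite{DHHRS}. Exotic 4-spheres were announced in December 2026; see \cite{AP26,Verjovsky} for accounts of these claims, which we do not use.

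Behind these constructions lies the botany problem: given a topological 4-manifold, classify its smooth structures (see \cite{Stern}). It has not been solved for any smoothable closed 4-manifold. Markov's theorem \cite{Markov}, that 4-manifolds cannot be recognized algorithmically, does not rule out a solution. In his proof and its refinements \cite{Gordon,Tancer}, the manifolds that must be told apart have different fundamental groups. So it remained conceivable that the smooth structures within each homeomorphism type are classified by computable invariants.

We show that they are not, and that the botany problem is as hard as it could be. An equivalence relation on $\N$ is \emph{computably enumerable} if some algorithm lists the equivalent pairs. For algorithmic purposes, a smooth 4-manifold is given by a combinatorial triangulation; the smooth and PL categories agree in this dimension.

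\begin{theorem}\label{thm:main}
There is a closed, connected, oriented topological 4-manifold $M$ with the following property. For every computably enumerable equivalence relation $\sim$ on $\N$, there is a computable sequence $M_0,M_1,\dots$ of smooth manifolds, all homeomorphic to $M$, such that
\[
M_i \text{ is diffeomorphic to } M_j \quad\Longleftrightarrow\quad i\sim j .
\]
The group $\pi_1(M)$ is residually finite and has solvable word problem.
\end{theorem}

Diffeomorphism of triangulated 4-manifolds is itself computably enumerable, so no more complicated relation could appear in Theorem \ref{thm:main}.

\begin{corollary}\label{cor:main}
Let $M$ be the manifold of Theorem \ref{thm:main}.
\begin{enumerate}
\item There is a smooth structure $M_0$ on $M$ such that no algorithm decides whether a given smooth manifold, known to be homeomorphic to $M$, is diffeomorphic to $M_0$.
\item There is an algorithm that assigns a smooth structure on $M$ to each finite group presentation, so that two presentations receive diffeomorphic structures if and only if they present isomorphic groups. The same holds for closed triangulated manifolds of all dimensions, up to PL homeomorphism.
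\end{enumerate}
\end{corollary}

In particular, no computable list of invariants taking integer values, gauge-theoretic or otherwise, separates all of the smooth structures on $M$.

\subsection{Smooth structures from loops}

Levine, Lidman, and Piccirillo \cite[\S5.2]{LLP} produced exotica by taking the circle sum of a product $Y^3\times S^1$ with an exotic manifold having fundamental group $\Z$. We take such sums along arbitrary loops in a more general manifold. The homeomorphism type of the result does not depend on the loop, but the smooth structure does. Throughout, let
\[
U=4\cptwo\conn 21\cptwobar .
\]

\begin{construction}\label{constr:sum}
In Section \ref{sec:block} we associate to each knot $K$ a smooth manifold $B_K$ homeomorphic to $(S^1\times S^3)\conn U$. Let $B_K^\circ$ be the exterior of an oriented circle generating $\pi_1(B_K)$. Let $X$ be a closed, connected, oriented, smooth 4-manifold, and represent $\gamma_1,\dots,\gamma_n\in\pi_1(X)$ by disjoint embedded circles. Define $X(\gamma_1,\dots,\gamma_n)$ by replacing a tubular neighborhood of each circle with a copy of $B_K^\circ$. The gluing maps reverse the boundary orientations and match the directions of the circles.
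\end{construction}

\begin{definition}\label{def:admissible}
We call $X$ \emph{admissible} if $\pi_2(X)$ is finitely generated over $\Z[\pi_1(X)]$, and every compact subset of the universal cover $\wt X$ has a neighborhood that embeds smoothly in a connected sum of copies of $S^1\times S^3$.
\end{definition}

For example, closed oriented hyperbolic 4-manifolds are admissible.

\begin{theorem}\label{thm:loops}
Let $X$ be admissible and let $\pi=\pi_1(X)$. There is a knot $K$, depending only on $X$, for which the following hold whenever the elements $\gamma_i,\gamma_i'\in\pi$ have infinite order.
\begin{enumerate}
\item $X(\gamma_1,\dots,\gamma_n)$ is homeomorphic to $X\conn nU$.
\item Its diffeomorphism type depends only on the conjugacy classes of the $\gamma_i$.
\item If $X(\gamma_1,\dots,\gamma_n)$ is diffeomorphic to $X(\gamma_1',\dots,\gamma_n')$, then there is $\alpha\in\Aut(\pi)$ such that each $\alpha(\gamma_i)$ has a nontrivial power conjugate to a power of some $\gamma_j'$.
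\end{enumerate}
\end{theorem}

When $X$ is hyperbolic, Mostow rigidity turns (3) into a geometric statement. Each closed geodesic $\gamma$ gives a smooth structure $X(\gamma)$ on $X\conn U$, and this structure determines the image of the geodesic up to isometries of $X$.

To prove Theorem \ref{thm:main}, we use one loop to remove the ambiguity coming from $\alpha$. A second loop then records a conjugacy class in a group of Miller's \cite{Miller}.

\subsection{An invariant from the universal cover}

The invariant of \cite{LLP} is defined using hypersurfaces dual to a class in $H^1$, whereas our loops may be nullhomologous. We use surfaces in the universal cover instead.

\begin{definition}\label{def:invariant}
A closed, connected, oriented, smoothly embedded surface $S$ in an oriented 4-manifold is \emph{$k$-small} if $g(S)\le k$ and $|S\cdot S|\le k$. For a connected, oriented, smooth 4-manifold $M$, define
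\[
A_k(M)=H_2(\wt M;\Z)\big/\gen{\,[S] : S\subset\wt M \text{ is $k$-small}\,}.
\]
This is a module over $\Z[\pi_1(M)]$.
\end{definition}

The adjunction inequality usually gives only one-sided information about invariants of this kind. For suitable $k$ and $K$, however, we can compute this one exactly:
\begin{equation}\label{eq:module}
A_k\big(X(\gamma_1,\dots,\gamma_n)\big)\;\cong\;\bigoplus_{i=1}^n \Z[\pi/\gen{\gamma_i}].
\end{equation}
The loops are then recovered from the stabilizers of nonzero elements.

\subsection{Earlier work and limitations}

Gompf \cite{GompfGenera} used genus functions, including those of universal covers, to distinguish smoothings of open 4-manifolds. Davis, Hayden, Huang, Ruberman, and Sunukjian \cite{DHHRS} distinguished closed manifolds by embedding compact pieces of the universal cover in a manifold with an adjunction inequality. Both ideas are used here. Our block is a torus sum in the style of \cite{FSfake,GompfSum,MT}. Knot surgery on a torus that runs around the generator of $\pi_1=\Z$ is taken from \cite{LLP}, and the groups in Section \ref{sec:miller} are due to Miller \cite{Miller}. To our knowledge, the computation \eqref{eq:module} and the results stated above are new.

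The method needs a fundamental group with unsolvable conjugacy problem in order to produce undecidability. It does not decide whether the botany problem is solvable for simply connected manifolds, or for those with fundamental group $\Z$.

\subsection*{Organization}
Section \ref{sec:background} states the results from 4-manifold theory that we use. Section \ref{sec:blocks} introduces the building blocks. In Section \ref{sec:invariant} we establish \eqref{eq:module} and prove Theorem \ref{thm:loops}. Section \ref{sec:groups} contains the group theory and the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\section{Background}\label{sec:background}

Homology is taken with integer coefficients unless otherwise indicated. All of the gauge theory in this paper is contained in the following statement.

\begin{theorem}[Adjunction inequality]\label{thm:adjunction}
Let $Z$ be a closed symplectic 4-manifold with $b^+(Z)>1$ and canonical class $\kappa$. If $S\subset Z$ is a closed, connected, oriented, smoothly embedded surface of positive genus, then
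\[
|\gen{\kappa,[S]}|+S\cdot S\le 2g(S)-2 .
\]
\end{theorem}

Indeed, Taubes \cite{Taubes1,Taubes2} showed that $\kappa$ is a Seiberg--Witten basic class and that $Z$ has simple type. The inequality then holds by \cite{KM,MST} when $S\cdot S\ge0$, and by \cite[Corollary 1.7]{OS} when $S\cdot S<0$. After adding a trivial handle if $S$ is a sphere, we conclude that for $k\ge1$,
\begin{equation}\label{eq:small}
|\gen{\kappa,[S]}|\le 3k\qquad\text{for every $k$-small surface } S\subset Z.
\end{equation}

Let $E_K$ denote the exterior of a knot $K\subset S^3$, with meridian $m$ and longitude $\ell$. \emph{Knot surgery} \cite{FS} on a square-zero torus $T$ replaces a neighborhood $\nu T$ with $S^1\times E_K$, identifying $\ell$ with a meridian of $T$. We write $T'$ for the torus $S^1\times m$ in the boundary of $S^1\times E_K$. It is a parallel copy of $T$.

\begin{proposition}\label{prop:symplectic}
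Let $T_1,\dots,T_r$ be disjoint oriented Lagrangian tori in a closed symplectic 4-manifold $Z_0$, linearly independent in $H_2(Z_0;\R)$. Let $Z$ be obtained by knot surgery on each $T_j$, using a fibered knot $K$ of genus $g$. There is a class $\kappa_0\in H^2(Z)$ such that, for each $\varepsilon\in\{\pm1\}^r$, the oriented manifold $Z$ has a symplectic form with canonical class
\[
\kappa_0+2g\sum_j\varepsilon_j\PD[T_j'].
\]
\end{proposition}

\begin{proof}
By \cite[Lemma 1.6]{GompfSum}, an arbitrarily small perturbation of the symplectic form makes each $\varepsilon_jT_j$ a positively oriented symplectic torus. This does not change the canonical class of $Z_0$. Knot surgery is a fiber sum with $S^1\times S^3_0(K)$ along a section of its fibration over $T^2$. Give this manifold a Thurston symplectic form or its negative, according to $\varepsilon_j$, scaled so that the areas of the tori agree. Then the sum is symplectic \cite[Theorem 1.4]{GompfSum}.

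Let $\kappa_0$ be the pullback of the canonical class of $Z_0$ under the degree-one map $Z\to Z_0$ that collapses each $S^1\times E_K$ onto $\nu T_j$. The new canonical class differs from $\kappa_0$ by a class supported in the surgery regions. The group $H^2(S^1\times E_K,\partial)\cong\Z$ is generated by $\PD[T_j']$, and the coefficient is found by evaluating on a fiber surface for $K$. This symplectic surface replaces a symplectic meridian disk, with the same trivialized normal bundle along the boundary. Its Euler characteristic is smaller by $2g$, so the coefficient is $2g\varepsilon_j$.
\end{proof}

Finally, we need a theorem of Hambleton and Teichner \cite[Corollary 3]{HT}.

\begin{theorem}\label{thm:HT}
A closed, oriented topological 4-manifold with fundamental group $\Z$ and $b_2-|\sigma|\ge6$ is homeomorphic to the connected sum of $S^1\times S^3$ with a simply connected 4-manifold.
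\end{theorem}

\section{Building blocks}\label{sec:blocks}

\subsection{The manifolds \texorpdfstring{$B_K$}{B\_K}}\label{sec:block}

Write $T^4=S^1\times T^3$, with coordinates $(x,y_1,y_2,y_3)$ and symplectic form
\[
dx\wedge(dy_1+dy_2)+dy_2\wedge dy_3+dy_3\wedge dy_1 .
\]
Choose disjoint circles $c_1,c_1',c_2,c_3\subset T^3$, with $c_i$ parallel to the $y_i$-axis and $c_1'$ parallel to $c_1$. The tori $S^1\times c_1$, $S^1\times c_2$, and $F=S^1\times c_1'$ are symplectic, and $T=S^1\times c_3$ is Lagrangian. Let $D$ be a torus on which $x$ and $y_3$ are constant, chosen to miss the first three tori. It meets $T$ transversely in one point.

\begin{construction}\label{constr:block}
Form the symplectic sum of $T^4$ with two copies of the rational elliptic surface $E(1)$, identifying regular fibers with $S^1\times c_1$ and $S^1\times c_2$. Blow up a point away from $T$, $F$, and $D$, and call the resulting symplectic manifold $B$. Let $E=B\smallsetminus\Int\nu T$. Define
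\[
B_K=E\cup(S^1\times E_K)
\]
by knot surgery on $T$, where $m$ is glued to the $x$-circle and the $S^1$ factor of $S^1\times E_K$ is glued to a pushoff of $c_3$. Let $\Gamma\subset\Int E$ be a circle parallel to $c_3$, and let $B_K^\circ=B_K\smallsetminus\Int\nu\Gamma$.
\end{construction}

\begin{lemma}\label{lem:blocktop}
The group $\pi_1(B_K)$ is infinite cyclic, generated by $\Gamma$. The manifold $B_K$ is homeomorphic to $(S^1\times S^3)\conn U$, and $B_K^\circ$ is homeomorphic to $(S^1\times D^3)\conn U$.
\end{lemma}

\begin{proof}
The complement of a regular fiber in $E(1)$ is simply connected. Hence $\pi_1(B)$ is the quotient of $\pi_1(T^4)$ by the $x$-, $y_1$-, and $y_2$-circles. Moreover, the $x$-circle is nullhomotopic in $E$, since it can be slid to the boundary of one of the $E(1)$ pieces. The knot group is normally generated by $m$, so it maps trivially to $\pi_1(B_K)$. Van Kampen's theorem now gives $\pi_1(B_K)=\pi_1(E)/\langle\!\langle\ell\rangle\!\rangle=\pi_1(B)$.

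We have $\chi(B_K)=25$ and $\sigma(B_K)=-17$, so $b^+=4$ and $b^-=21$. The intersection form is odd because of the blowup. Theorem \ref{thm:HT} and Freedman's classification \cite{Freedman} identify $B_K$ with $(S^1\times S^3)\conn U$. Homotopic locally flat circles in a 4-manifold are isotopic, and their normal bundles are unique \cite{FQ}. We may therefore take the homeomorphism to carry $\nu\Gamma$ to a standard neighborhood of $S^1\times\{\mathrm{pt}\}$.
\end{proof}

The universal cover of $B_K$ decomposes as
\[
\wt B_K=\wt E\cup(\R\times E_K),
\]
where $\wt E$ is an infinite cyclic cover of $E$ that does not depend on $K$. The torus $T'$ lifts to a properly embedded cylinder $\wt T=\R\times m$. Let $\tau_0\colon H_2(\wt B_K)\to\Z$ be the intersection number with $\wt T$.

\begin{lemma}\label{lem:kernel}
The map $\tau_0$ is surjective. There is an integer $k_0$, independent of $K$, such that $\ker\tau_0$ is generated by $k_0$-small surfaces in $\Int\wt E$.
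\end{lemma}

\begin{proof}
The punctured torus $D\cap E$ lifts to $\wt E$. Capping it with a Seifert surface for $K$ gives a class on which $\tau_0=\pm1$.

Consider the Mayer--Vietoris map $\partial\colon H_2(\wt B_K)\to H_1(\partial E_K)$. Its image vanishes in $H_1(E_K)$, so $\partial z$ is a multiple of $\ell$, and that multiple is $\pm\tau_0(z)$. Since $H_2(E_K)=0$, it follows that $\ker\tau_0$ is the image of $H_2(\wt E)$. As $E$ is compact and $\Z[t,t^{-1}]$ is Noetherian, $H_2(\wt E)$ is generated by the translates of finitely many closed, connected, embedded surfaces. Choose $k_0$ so that these are all $k_0$-small.
\end{proof}

The next lemma lets us apply the adjunction inequality to several copies of $\wt B_K$ at once.

\begin{lemma}\label{lem:embed}
Let $K$ be fibered of genus $g$, let $C\subset\wt B_K$ be a relatively compact open set, and let $r\ge1$. There exist a closed, connected, oriented 4-manifold $Z$ with $b^+(Z)>1$, orientation-preserving embeddings $e_1,\dots,e_r\colon C\to Z$ with disjoint images, and disjoint oriented tori $T_1',\dots,T_r'\subset Z$ such that:
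\begin{enumerate}
\item $e_j^{-1}(T_j')=\wt T\cap C$, compatibly with orientations, and $e_i^{-1}(T_j')=\varnothing$ for $i\ne j$;
\item for each $j$, there are two symplectic forms on $Z$ whose canonical classes differ by $4g\PD[T_j']$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $r\ge2$. Let $B^{(N)}$ be the $N$-fold cyclic cover of $B$. In it, $T$ has a connected Lagrangian preimage, while $F$ and $D$ each have $N$ disjoint lifts. Knot surgery on the preimage of $T$ gives the $N$-fold cyclic cover of $B_K$. For large $N$, the set $C$ projects injectively to this cover and misses a neighborhood of some lift of $F$.

Take $r$ copies of $B^{(N)}$. Sum them symplectically, along this lift of $F$, with $r$ parallel symplectic tori in $T^2\times T^2$. The result $Z_0$ contains $r$ disjoint Lagrangian tori. Each is paired with a lift of $D$, and different pairs are disjoint. The Lagrangian tori are thus linearly independent, and $b^+(Z_0)\ge r$. Let $Z$ be the result of knot surgery on all of them, and let $e_j$ embed $C$ in the $j$th summand. Then (1) holds by construction, and (2) follows from Proposition \ref{prop:symplectic} by changing the sign $\varepsilon_j$.
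\end{proof}

\subsection{Circle sums}

\begin{proposition}\label{prop:sum}
For any $X$ and $K$, the manifold $X(\gamma_1,\dots,\gamma_n)$ is homeomorphic to $X\conn nU$. Its diffeomorphism type depends only on $X$, $K$, and the conjugacy classes of the $\gamma_i$.
\end{proposition}

\begin{proof}
The first claim follows from Lemma \ref{lem:blocktop}, because every self-homeomorphism of $S^1\times S^2$ extends over $S^1\times D^3$.

For the second, freely homotopic collections of circles in a smooth 4-manifold are isotopic, so only the gluing maps matter. Up to isotopy, there are two allowed gluing maps for each circle \cite{Gluck}, and they differ by a change in the framing of $\Gamma$. Sweeping a short arc of $\Gamma$ across the exceptional sphere, which has odd square, gives an isotopy from $\Gamma$ to itself that changes the framing (see \cite[Proposition 5.2.4]{GS}). The two gluing maps therefore differ by a diffeomorphism that extends over $B_K^\circ$.
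\end{proof}

The inclusion $\partial B_K^\circ\to B_K^\circ$ is an isomorphism on fundamental groups. We use this to identify $\pi_1(X(\gamma_1,\dots,\gamma_n))$ with $\pi_1(X)$.

\subsection{Admissible manifolds from presentations}

An edge of a 2-complex is \emph{free} if the attaching maps of the 2-cells traverse it exactly once in total. We consider finite presentations whose presentation complex $P$ satisfies the following form of diagrammatic reducibility:
\begin{equation}\tag{$*$}\label{eq:star}
\text{every finite subcomplex of $\wt P$ that contains a 2-cell has a free edge.}
\end{equation}

\begin{lemma}\label{lem:admissible}
A group with a finite presentation satisfying \eqref{eq:star} is torsion-free, and is the fundamental group of an admissible 4-manifold.
\end{lemma}

\begin{proof}
The support of a nonzero 2-cycle has no free edge, so $H_2(\wt P)=0$. Thus $P$ is aspherical and the group is torsion-free.

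Let $V$ be an orientable 5-dimensional handlebody with one handle for each cell of $P$, in which the 2-handles run over the 1-handles as the relators prescribe. Set $X=\partial V$. The pair $(V,X)$ has only handles of index at least $3$, so $\pi_1(X)=\pi_1(P)$, and $H_3(\wt V,\wt X)$ is generated by the lifted cocores of the 2-handles. Since $H_2(\wt V)=0$, the module $\pi_2(X)=H_2(\wt X)$ is generated by the finitely many belt spheres of the 2-handles.

A compact subset of $\wt X$ has a neighborhood in $\partial V_0$, for some finite connected subhandlebody $V_0\subset\wt V$. A free edge corresponds to a 1-handle that is crossed once by one 2-handle and by no other, so that the pair can be deleted without changing the diffeomorphism type. By \eqref{eq:star}, we can delete all of the 2-handles of $V_0$ in this way. Hence $\partial V_0$ is a connected sum of copies of $S^1\times S^3$.
\end{proof}

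\section{Computing the invariant}\label{sec:invariant}

Fix an admissible manifold $X$ with fundamental group $\pi$. Choose an integer $k\ge\max(k_0,1)$ so large that $H_2(\wt X)$ is generated by $k$-small surfaces. This is possible because $\pi_2(X)$ is a finitely generated module. Then let $K$ be the torus knot $T_{2,4k+1}$, which is fibered of genus $2k$. The order of these choices is allowed because $k_0$ does not depend on $K$.

Let $\gamma_1,\dots,\gamma_n\in\pi$ have infinite order, and put $M=X(\gamma_1,\dots,\gamma_n)$. The circles lift to a locally finite family of lines in $\wt X$, indexed by
\[
\Omega=\bigsqcup_{i=1}^n\pi/\gen{\gamma_i}.
\]
Let $\wt X^\circ$ be the complement of open tubular neighborhoods of these lines. Then $\wt M$ is the union of $\wt X^\circ$ with one copy of $\wt B_K^\circ$ for each element of $\Omega$, glued along $\R\times S^2$. We call these copies \emph{chains}. Each chain contains a copy of the cylinder $\wt T$. Taking intersection numbers with all of these cylinders defines a homomorphism of $\Z[\pi]$-modules
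\[
\tau\colon H_2(\wt M)\to\Z[\Omega]=\bigoplus_{i=1}^n\Z[\pi/\gen{\gamma_i}].
\]

\begin{lemma}\label{lem:upper}
The map $\tau$ is surjective, and its kernel is generated by $k$-small surfaces.
\end{lemma}

\begin{proof}
By general position, a surface can be moved off a properly embedded 1-manifold by a small isotopy. Surjectivity therefore follows from Lemma \ref{lem:kernel}.

Since $H_1(\R\times S^2)=0$, the Mayer--Vietoris sequence shows that each class in $H_2(\wt M)$ is the sum of a class from $\wt X^\circ$ and classes from finitely many distinct chains. The map $\tau$ vanishes on the first, and sends the others to multiples of distinct basis elements. So if the sum lies in $\ker\tau$, then each term does.

The kernel of $H_2(\wt X^\circ)\to H_2(\wt X)$ is generated by the spheres $\{\mathrm{pt}\}\times S^2$, which are $0$-small. Together with the $k$-small generators of $H_2(\wt X)$, moved off the lines, these generate $H_2(\wt X^\circ)$. Likewise, by Lemma \ref{lem:kernel}, the classes in a chain on which $\tau$ vanishes are generated by $\{\mathrm{pt}\}\times S^2$ and by $k_0$-small surfaces that miss $\wt T$.
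\end{proof}

\begin{lemma}\label{lem:lower}
If $S\subset\wt M$ is $k$-small, then $\tau[S]=0$.
\end{lemma}

\begin{proof}
The surface $S$ meets only finitely many chains, say $r$ of them, and we may assume that $r\ge1$. Let $\tau_1,\dots,\tau_r$ be its intersection numbers with their cylinders. We will transfer $S$ to a closed symplectic manifold.

Each of the $r$ chains is attached by removing a tube $\R\times D^3$ from $\wt X$, removing another from a copy of $\wt B_K$, and identifying their boundaries. With suitable framings, the identification is the identity on $\R$ and a reflection on $S^2$. Choose a compact interval $I$ such that $S$ meets each of these $r$ hypersurfaces only within $\Int I\times S^2$. Now remove only the balls $I\times D^3$, and glue their boundaries by the same formula. This gives a connected sum
\[
\wt X\conn\wt B_K\conn\cdots\conn\wt B_K
\]
with $r$ copies of $\wt B_K$. It contains a neighborhood of $S$, because $S$ misses the remaining parts of the gluing hypersurfaces and misses all other chains.

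By admissibility, an open subset of $\wt X$ that contains the $r$ balls and the part of $S$ in $\wt X^\circ$ embeds in a connected sum $W$ of copies of $S^1\times S^3$. Orient $W$ so that the embedding preserves orientation, taking the open subset to be connected. Choose a relatively compact open set $C\subset\wt B_K$ containing $I\times D^3$ and the part of $S$ in each of the $r$ chains. Apply Lemma \ref{lem:embed} to obtain $Z$, the embeddings $e_j$, and the tori $T_j'$. Then a neighborhood of $S$ embeds in the manifold $Z'$ formed by joining $W$ to $Z$ with $r$ connected-sum tubes, attached to $Z$ at the balls $e_j(I\times D^3)$. In $Z'$ we have $S\cdot T_j'=\tau_j$.

These $r$ balls lie in a single ball $\Delta\subset Z$ disjoint from the tori. Thus $Z'$ is obtained from $Z$ by replacing $\Delta$ with $\Delta\conn q(S^1\times S^3)$, for some $q\ge0$. Surgery on $q$ standard circles in this region restores $\Delta$, and by general position the circles can be chosen to miss $S$. So $S$ embeds in $Z$ as a $k$-small surface with $S\cdot T_j'=\tau_j$.

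For each $j$, the manifold $Z$ has two canonical classes differing by $8k\PD[T_j']$. Applying \eqref{eq:small} to both gives $8k|\tau_j|\le6k$. Hence $\tau_j=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loops}]
Statements (1) and (2) are Proposition \ref{prop:sum}. By Lemmas \ref{lem:upper} and \ref{lem:lower}, the $k$-small surfaces generate exactly $\ker\tau$. This proves \eqref{eq:module}, with $k$ and $K$ independent of the loops.

A diffeomorphism as in (3) lifts to the universal covers, where it takes $k$-small surfaces to $k$-small surfaces whether or not it preserves orientation. We obtain $\alpha\in\Aut(\pi)$ and an isomorphism of abelian groups
\[
\Theta\colon\bigoplus_i\Z[\pi/\gen{\gamma_i}]\to\bigoplus_j\Z[\pi/\gen{\gamma_j'}]
\qquad\text{with}\qquad\Theta(hz)=\alpha(h)\Theta(z)\quad(h\in\pi).
\]
The element $\gamma_i$ fixes a nonzero $z$ in the domain, so $\alpha(\gamma_i)$ permutes the finite, nonempty support of $\Theta(z)$. Some positive power of $\alpha(\gamma_i)$ then fixes a coset $h\gen{\gamma_j'}$, and hence lies in $h\gen{\gamma_j'}h^{-1}$.
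\end{proof}

\begin{remark}
For the standard smooth structure on $X\conn nU$, the second homology of the universal cover is generated by $k$-small surfaces, so $A_k$ vanishes. All of the manifolds in Theorem \ref{thm:loops} with $n\ge1$ are therefore exotic.
\end{remark}

\section{Encoding equivalence relations}\label{sec:groups}

\subsection{Removing the automorphisms}

\begin{lemma}\label{lem:marker}
Let $G$ be a finitely generated group that is neither cyclic nor a nontrivial free product, and let $\pi=G*\gen{u}$ with $u$ of infinite order. There is an element $\delta\in\pi$, with positive exponent sum in $u$, with the following property. If $\alpha\in\Aut(\pi)$ and a nontrivial power of $\alpha(\delta)$ is conjugate to a power of $\delta$, then $\alpha$ agrees on $G$ with an inner automorphism of $\pi$.
\end{lemma}

\begin{proof}
Fouxe-Rabinovitch's generators for the automorphism group of a free product \cite{FR,Gilbert} show that, after composing with an inner automorphism, every $\alpha\in\Aut(\pi)$ has the form
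\begin{equation}\label{eq:aut}
\alpha|_G=\beta\in\Aut(G),\qquad\alpha(u)=au^{\epsilon}b\qquad(a,b\in G,\ \epsilon=\pm1).
\end{equation}
Let $g_1,\dots,g_n$ be distinct nontrivial generators of $G$, so that $n\ge2$. Define
\[
(c_1,\dots,c_{n+4})=(1,1,1,g_1,g_1,g_2,g_3,\dots,g_n),\qquad\delta=uc_1\,uc_2\cdots uc_{n+4}.
\]
For $\alpha$ as in \eqref{eq:aut}, the element $\alpha(\delta)$ is conjugate to $u^\epsilon d_1\cdots u^\epsilon d_{n+4}$, where $d_i=b\beta(c_i)a$. Note that $d_i=d_j$ if and only if $c_i=c_j$.

Extend both sequences periodically. All of the letters $u^{\pm1}$ in each word have the same sign, so there is no cancellation among them. By the normal form theorem for free products, the hypothesis on $\alpha(\delta)$ says that $(d_i)$ is a shift of $(c_i)$ if $\epsilon=1$, and a shift of $(c_{-i}^{-1})$ if $\epsilon=-1$. Each period of $(c_i)$ has exactly one constant run of length three, which is followed by a run of length two and preceded by a run of length one. The same is true of $(d_i)$, in the same positions. Hence $\epsilon=1$ and $d_i=c_i$ for all $i$. Taking $i=1$ gives $ba=1$, and then $\beta(g_j)=b^{-1}g_jb$ for all $j$.
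\end{proof}

\begin{theorem}\label{thm:conjugacy}
Let $G$ be neither cyclic nor a nontrivial free product, and suppose that $G$ has a finite presentation satisfying \eqref{eq:star}. Then there are a closed, connected, oriented topological 4-manifold $M$ with $\pi_1(M)\cong G*\Z$, and smooth manifolds $M(\gamma)$ homeomorphic to $M$ for $\gamma\in G\smallsetminus\{1\}$, such that:
\begin{enumerate}
\item if $\gamma$ and $\gamma'$ are conjugate in $G$, then $M(\gamma)$ and $M(\gamma')$ are diffeomorphic;
\item if $M(\gamma)$ and $M(\gamma')$ are diffeomorphic, then $\gamma$ and $\gamma'$ have nontrivial powers that are conjugate in $G$;
\item a triangulation of $M(\gamma)$ can be computed from a word representing $\gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Adding a generator $u$ to the presentation preserves \eqref{eq:star}, since the new universal cover is a union of edges and disjoint copies of the old one. By Lemma \ref{lem:admissible}, the group $\pi=G*\gen u$ is torsion-free and is the fundamental group of an admissible manifold $X$. Let $K$ be as in Theorem \ref{thm:loops}, let $\delta$ be as in Lemma \ref{lem:marker}, and set
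\[
M=X\conn2U,\qquad M(\gamma)=X(\gamma,\delta).
\]
The homeomorphism type and statement (1) follow from Theorem \ref{thm:loops}.

For (2), let $\alpha$ be the automorphism provided by Theorem \ref{thm:loops}(3). By \eqref{eq:aut}, $\alpha$ preserves the exponent sum in $u$ up to sign. This sum vanishes on $\gamma$ and $\gamma'$ but not on $\delta$. Consequently a nontrivial power of $\alpha(\delta)$ is conjugate to a power of $\delta$, and a nontrivial power of $\alpha(\gamma)$ is conjugate to a power of $\gamma'$. By Lemma \ref{lem:marker}, $\alpha(\gamma)$ is conjugate to $\gamma$. So $\gamma$ and $\gamma'$ have nontrivial powers that are conjugate in $\pi$, and the retraction $\pi\to G$ shows that they are conjugate in $G$.

For (3), fix triangulations of $B_K^\circ$ and of $X(\delta)$, together with edge loops in $X(\delta)$ representing the generators of $G$. Given a word, search through iterated barycentric subdivisions for an embedded edge loop together with a simplicial homotopy to that word. Delete the interior of a second derived neighborhood of the loop. Then search for a simplicial isomorphism between subdivisions of the new boundary and of $\partial B_K^\circ$ that acts as required on $H_1$ and $H_3$, and use it to attach $B_K^\circ$. Both searches terminate. By general position and Proposition \ref{prop:sum}, the result is $M(\gamma)$, regardless of the choices made.
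\end{proof}

\subsection{Miller's groups}\label{sec:miller}

Let $Q=\gen{x_1,\dots,x_n\mid r_1,\dots,r_m}$ be a finitely presented group with $n\ge1$, and let $F_n$ be the free group on the $x_i$. Let $\Phi$ be the free group on letters $\theta_1,\dots,\theta_n,t_1,\dots,t_m$. It acts on the free group $F_n*\gen q$ by fixing $F_n$ pointwise and setting
\[
\theta_i(q)=x_iqx_i^{-1},\qquad t_j(q)=r_jq .
\]
Following Miller \cite{Miller}, define $G_Q=(F_n*\gen q)\rtimes\Phi$. We include proofs of the properties that we need.

\begin{lemma}\label{lem:miller}
The group $G_Q$ satisfies the hypotheses of Theorem \ref{thm:conjugacy}. The group $G_Q*\Z$ is residually finite and has solvable word problem. For $w,w'\in F_n$, the following are equivalent:
\begin{enumerate}
\item $w$ and $w'$ are conjugate in $Q$;
\item $qw$ and $qw'$ are conjugate in $G_Q$;
\item $qw$ and $qw'$ have nontrivial powers that are conjugate in $G_Q$.
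\end{enumerate}
\end{lemma}

\begin{proof}
A nontrivial, finitely generated, normal subgroup of a nontrivial free product has finite index, because it acts cocompactly on the Bass--Serre tree, whose edge stabilizers are trivial. The subgroup $F_n*\gen q$ therefore shows that $G_Q$ is not a free product. A split extension of a finitely generated residually finite group by a residually finite group is residually finite. Residual finiteness passes to free products, and a finitely presented residually finite group has solvable word problem.

To verify \eqref{eq:star}, present $G_Q$ with relations $sys^{-1}=s(y)$, where $s$ is a generator of $\Phi$ and $y\in\{x_1,\dots,x_n,q\}$. Call the corresponding 2-cells \emph{$y$-cells}. The complex $\wt P$ maps to the Cayley tree of $\Phi$, with each 2-cell lying over an edge and each $y$-edge lying over a vertex. Let $P_0\subset\wt P$ be a finite subcomplex containing a 2-cell. The edges lying under its 2-cells form a finite forest. Let $v$ be a leaf of this forest, and let $e$ be its edge. A 2-cell of $P_0$ that contains an edge over $v$ must lie over $e$. Since $q$ occurs exactly once in $s(q)$ and does not occur in $s(x_i)=x_i$, each $q$-edge over $v$ is traversed exactly once by the 2-cells of $\wt P$ over $e$. So if $P_0$ has a $q$-cell over $e$, its $q$-edge over $v$ is free in $P_0$. Otherwise, the 2-cells of $P_0$ over $e$ are all $x_i$-cells. These are squares with distinct edges over $v$, and those edges are free.

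It remains to prove the equivalences. Each $\varphi\in\Phi$ acts by $\varphi(q)=aqb^{-1}$ with $a,b\in F_n$. The pairs $(a,b)$ that occur form the subgroup of $F_n\times F_n$ generated by the $(x_i,x_i)$ and the $(r_j,1)$. This is Mihailova's subgroup
\[
H=\{(a,b):a=b\text{ in }Q\}.
\]
In the free group $F_n*\gen q$, the element $\varphi(qw)$ is conjugate to $qb^{-1}wa$, and two elements $qv$, $qv'$ with $v,v'\in F_n$ are conjugate only if $v=v'$. Thus (2) holds if and only if $w'=b^{-1}wa$ for some $(a,b)\in H$. This condition implies (1). Conversely, if $w'=b^{-1}wb$ in $Q$, then $a=w^{-1}bw'$ satisfies it.

Clearly (2) implies (3). Suppose that $(qw)^p$ is conjugate to $(qw')^{p'}$, with $p,p'\ne0$. The exponent sum in $q$ is a homomorphism $G_Q\to\Z$, so $p=p'$. Then $\varphi(qw)^p$ is conjugate to $(qw')^p$ in $F_n*\gen q$, for some $\varphi\in\Phi$. Roots in a free group are unique, so (2) holds.
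\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\sim_e$ be the equivalence relation generated by the pairs listed by the $e$th algorithm. Every computably enumerable equivalence relation on $\N$ equals some $\sim_e$. Consider the group with generators $y_{e,i}$, for $e,i\in\N$, and relations $y_{e,i}=y_{e,j}$ whenever $i\sim_ej$. It is free on the equivalence classes, and its presentation is computably enumerable. By the Higman--Neumann--Neumann and Higman embedding theorems \cite[Chapter IV]{LS}, it embeds in a finitely presented group $Q_0$, and a word $v_{e,i}$ for the image of $y_{e,i}$ can be computed from $(e,i)$. (This step is also in \cite{Miller}.)

Let $Q=Q_0*\gen z$ and $w_{e,i}=zv_{e,i}$. By the normal form theorem for free products, $w_{e,i}$ and $w_{e,j}$ are conjugate in $Q$ if and only if $v_{e,i}=v_{e,j}$ in $Q_0$, that is, if and only if $i\sim_ej$.

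Let $M$ be the manifold that Theorem \ref{thm:conjugacy} associates to $G_Q$. It does not depend on $e$, and its fundamental group has the stated properties by Lemma \ref{lem:miller}. Given $\sim$, fix $e$ such that $\sim$ equals $\sim_e$, and set
\[
M_i=M(qw_{e,i}).
\]
This is a computable sequence of smooth manifolds homeomorphic to $M$. By Theorem \ref{thm:conjugacy} and Lemma \ref{lem:miller}, $M_i$ is diffeomorphic to $M_j$ if and only if $w_{e,i}$ and $w_{e,j}$ are conjugate in $Q$. As we have seen, this happens exactly when $i\sim j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (1), let $J\subset\N$ be a computably enumerable, noncomputable set containing $0$. Apply Theorem \ref{thm:main} to the relation whose classes are $J$ and the singletons outside $J$. Then $M_i$ is diffeomorphic to $M_0$ if and only if $i\in J$.

For (2), number the finite presentations, or the finite simplicial complexes, in a computable way. Isomorphism of finitely presented groups is computably enumerable by Tietze's theorem. PL homeomorphism of finite complexes is computably enumerable by Alexander's theorem on stellar moves. Apply Theorem \ref{thm:main} to each of these relations.
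\end{proof}

\end{document}
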